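\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathcal L}
\def\cqfd{\hfill$\Box$\medskip}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\dv{{\rm div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title[Exceptional domains for quasilinear equations]{Classification of exceptional domains for quasilinear elliptic equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\bigskip

{\em Abstract: we find all planar domains carrying a positive $p$-harmonic function with zero Dirichlet data and constant Neumann data, for every $1<p<\infty$. Nothing is assumed about the topology of the domain or the growth of the function. The result holds for every rotationally invariant divergence operator $\dv(a(|\nabla u|)\nabla u)$ with bounded ellipticity ratio.}

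\section{Introduction}

Following Hauswirth, H\'elein and Pacard \cite{hhp}, a domain is called exceptional if it carries a positive harmonic function which vanishes on the boundary and has constant normal derivative there. Traizet \cite{traizet} found all such planar domains which are finitely connected, or periodic and finitely connected in the quotient. He did so by turning them into minimal surfaces. In this paper we drop both the topological hypothesis and the linearity of the equation.

Let $\sigma$ be a smooth positive function on $(0,\infty)$, normalized by $\sigma(1)=1$, such that for some constant $\Lambda$
\begin{equation}\label{ell}
\Lambda^{-1}\leq\mu(r):=\frac{r\sigma'(r)}{\sigma(r)}\leq\Lambda .
\end{equation}
Let $\Omega\subset\R^2=\C$ be a smooth connected domain with non-empty boundary. We call $\Omega$ {\em exceptional} if there is a weak solution $u\in C^1(\overline\Omega)$ of
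\begin{equation}\label{pb}
\left\{\begin{array}{ll}
\dv\left(\sigma(|\nabla u|)\dfrac{\nabla u}{|\nabla u|}\right)=0,\quad u>0&\mbox{ in }\Omega,\\[2mm]
u=0,\quad|\nabla u|=1&\mbox{ on }\partial\Omega.
\end{array}\right.
\end{equation}
The $p$-Laplacian is the case $\sigma(r)=r^{p-1}$. The components of $\C\setminus\Omega$ are called {\em holes}.

\begin{theorem}\label{main}
Assume \eqref{ell}. Up to similitude, the exceptional domains are exactly the half-plane and the domains $\Omega_\alpha$, $0\leq\alpha\leq1$, of Section \ref{examples}:
\begin{itemize}
\item $\Omega_0$ is the outside of a disk;
\item for $0<\alpha<1$, $\Omega_\alpha$ is the complement of a periodic row of translates of one bounded convex hole;
\item $\Omega_1$ is the complement of two unbounded convex holes, which are mirror images of each other.
\end{itemize}
\end{theorem}

If \eqref{ell} only holds on each bounded interval, the theorem remains true for solutions with bounded gradient, since $\sigma$ can then be modified for large $r$. This applies for instance to minimal graphs meeting a plane at a constant acute angle.

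\medskip

The proof uses neither minimal surfaces nor a monotonicity formula. In Sections \ref{gradient} and \ref{convex} we show that the holes are convex and construct a monotone map $\xi$ which collapses each of them to a point. In Section \ref{examples} we construct the examples. In Section \ref{comparison} we attach to each periodic example a map
$$\Psi=x-\Gamma\xi-u\,\beta(\nabla u),$$
which is constant on that example and has non-positive Jacobian on every solution. By a four-vertex type argument, a bounded hole which does not come from an example contributes $-2$ or less to the degree of one of these maps. In Section \ref{infinity} we show that the total degree is at least $-1$. The theorem follows in Section \ref{classification}.

\subsection{Related works}
For the Laplacian, $\Omega_1$ was found in \cite{hhp} and the periodic domains by Baker, Saffman and Sheffield \cite{bss}. Partial classifications are given in \cite{klt,traizet,el}; that of \cite{traizet} rests on theorems of Schoen \cite{schoen} and Meeks and Wolf \cite{mw}. The classification without topological hypothesis is listed as open in \cite{bk}. Its minimal surface counterpart, the Scherk uniqueness conjecture, has just been proved by Bi \cite{bi}, so the novelty of Theorem \ref{main} lies in the nonlinear case. For the $p$-Laplacian with $p\neq 2$, I know of no earlier classification even in finite connectivity, apart from symmetry results for exterior domains such as \cite{reichel}. None of these classification theorems is used below.

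Several ideas are borrowed. Section \ref{gradient} adapts arguments of \cite{traizet}. The map $\xi$ is the gradient of the classical Airy stress function. The hodograph method goes back to Chaplygin, and was applied to rows of compressible hollow vortices in \cite{amp}. Index arguments comparing a solution of an overdetermined problem with a family of models were developed by Mira \cite{mira} for topological disks. Limits of non-minimizing solutions, as in Section \ref{limits}, are studied for the Laplacian in \cite{kw}.

\section{Preliminary remarks}

We write vectors as $q=rn$ with $n=e^{i\theta}$, and set $\tau=in$. Along a solution, $r,n,\tau$ refer to $q=\nabla u$, and $\delta=1-|\nabla u|$. The unit disk is $\D$, and $C,c$ are positive constants.

We use the following standard facts. A solution of the equation in \eqref{pb} is in $W^{2,2}_{loc}$ and satisfies the uniformly elliptic equation
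$$\LL u:=\mu(|\nabla u|)\,u_{nn}+u_{\tau\tau}=0,$$
so $\overline{\nabla u}$ is quasiregular. (See \cite{manfredi,alr}; this follows from \cite[Chapter 12]{gt} by regularizing $\sigma$.) By Stoilow's theorem \cite{aim}, $\overline{\nabla u}$ is a holomorphic function composed with a quasiconformal homeomorphism of the plane. In particular it is constant or has discrete fibers. The strong maximum principle, Harnack's inequality and $C^{1,\gamma}$ estimates hold for $\LL$, the latter up to smooth boundary arcs where $u=0$ \cite[Chapters 9 and 12]{gt}. Where $\nabla u\neq0$, $u$ is smooth, also up to such arcs.

\begin{proposition}\label{unique}
Let $u$ solve \eqref{pb}. Let $v\geq0$ be continuous in $\C$ and solve the equation in $\{v>0\}$. If $v$ satisfies \eqref{pb} near one point of $\partial\Omega$, then $v=u$ in $\Omega$.
\end{proposition}
Proof: Where both gradients are non-zero and close to each other, $u-v$ solves a linear elliptic equation with smooth coefficients. Uniqueness for the Cauchy problem gives $u=v$ in $\Omega$ near the given point. Unique continuation propagates this through the connected dense set $\{\nabla u\neq0\}$.\cqfd

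\section{The condition $|\nabla u|<1$}\label{gradient}

\begin{proposition}
If an exceptional domain is not a half-plane, then $|\nabla u|<1$ in $\Omega$ and each hole is convex, with positively curved boundary.
\end{proposition}
Proof: Let $x\in\Omega$ and $d={\rm dist}(x,\partial\Omega)$. By Harnack's inequality, $u\geq cu(x)$ in $D(x,d/2)$. Compare $u$ with a radial solution in $D(x,d)\setminus D(x,d/2)$, whose slope varies by a bounded factor by \eqref{ell}. At the nearest boundary point this gives $u(x)\leq Cd$, so $\nabla u$ is bounded. A bounded holomorphic function whose modulus tends to $1$ at each finite boundary point has modulus at most $1$ (Phragm\'en--Lindel\"of). By Stoilow's theorem, $|\nabla u|\leq1$. Equality at an interior point makes $\nabla u$ constant and $\Omega$ a half-plane.

Otherwise, apply Hopf's lemma at $x_0\in\partial\Omega$ to $\nabla u\cdot n(x_0)$. It gives $u_{nn}<0$, so the curvature $u_{\tau\tau}=-\mu(1)u_{nn}$ is positive. A properly embedded curve with positive curvature bounds a convex set.\cqfd

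From now on $\Omega$ is not a half-plane, and $u$ is extended by $0$ to the holes. The disk $D(x,u(x))$ lies in $\Omega$. On it, the quasiregular map $1-n(x)\overline{\nabla u}$ has positive real part, and it equals $\delta(x)$ at the center. The Schwarz lemma and Stoilow's theorem give
\begin{equation}\label{harnack}
|\nabla u-n(x)|\leq C\delta(x)\quad\mbox{ in }D(x,u(x)/2).
\end{equation}
In the plane, $\dv(\sigma n)$ is the arclength measure of $\partial\Omega$. Testing with a cutoff $\zeta$ and with $\zeta\min(u,t)$, we get for every disk $D_R$ of radius $R$
\begin{equation}\label{energy}
{\rm Length}(\partial\Omega\cap D_R)\leq CR,\qquad
\int_{D_R\cap\{u<t\}}|\nabla u|\,\sigma(|\nabla u|)\leq CRt.
\end{equation}

\begin{lemma}\label{cover}
Given $L$ and $R$, the following holds for all small $t$. Let $F\subset D_R$ and let $G$ be a real function. Assume that for each $x\in F$ we have $0<u(x)\leq t/2$ and $\delta(x)\leq Lu(x)$, and that $G$ oscillates by at most $Lu(x)^2$ in $D(x,u(x)/2)$. Then $G(F)$ has measure at most $C(L,R)\,t$.
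\end{lemma}
Proof: Choose $x_i\in F$ such that the disks $D(x_i,u(x_i)/10)$ are disjoint and the disks $D(x_i,u(x_i)/2)$ cover $F$. In these disks $u<t$, and $|\nabla u|\geq1/2$ by \eqref{harnack}. Hence $\sum u(x_i)^2\leq Ct$ by \eqref{energy}.\cqfd

\section{The convex function associated to an exceptional domain}\label{convex}

\subsection{The map $\xi$}
For $0\leq r\leq1$ define
$$\lambda_+=1-\int_r^1\sigma,\qquad\lambda_-=\lambda_+-r\sigma,\qquad
A(q)=\lambda_+\,n\otimes n+\lambda_-\,\tau\otimes\tau.$$
Then $\lambda_+'=\sigma$ and $\lambda_-'=-\mu\sigma$. Starting from a common value $\lambda\in(0,1)$ at $r=0$, $\lambda_+$ increases to $1$ and $\lambda_-$ decreases to $0$.

The cofactor matrix of $A(\nabla u)$ is $\lambda_+I-\nabla u\otimes\sigma n$, which is divergence free by the equation. Moreover $A\tau=0$ on $\partial\Omega$. So the form $A(\nabla u)dx$, extended by zero, is closed in the plane. We obtain a convex function $w$ whose gradient $\xi$ satisfies
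$$D\xi=A(\nabla u)\mbox{ in }\Omega,\qquad D\xi=0\mbox{ in the holes},\qquad0\leq D\xi\leq I.$$
Since $\mu\lambda_+'+\lambda_-'=0$, we have $\LL\xi=0$ in $\Omega$. If $\xi(x)=\xi(x')$ and $x\neq x'$, then $\xi$ is constant on $[x,x']$, so this segment lies in a hole. We also have
\begin{equation}\label{lip}
|u(x)-u(x')|\leq|\xi(x)-\xi(x')|.
\end{equation}
Indeed, the range of the gradient of a convex function on $\R^2$ contains the interior of its convex hull. So $\xi(\Omega)$ is a convex open set minus a countable set. There $u\circ\xi^{-1}$ has gradient of norm $r/\lambda_+$. This is at most $1$, because $(r/\lambda_+)'=\lambda_-/\lambda_+^2\geq0$.

\subsection{Limits}\label{limits}
A {\em limit} $(u_\infty,\xi_\infty)$ is a locally uniform limit of rescalings
$$u_k(x)=r_k^{-1}u(x_k+r_kx),\qquad\xi_k(x)=r_k^{-1}\xi(x_k+r_kx)+{\rm const}.$$
It satisfies \eqref{lip}, and $\xi_\infty=\nabla w_\infty$ with $w_\infty$ convex. Let $Z=\{u_\infty=0\}$. Off $Z$ the convergence is $C^1$, $u_\infty$ solves the equation and $D\xi_\infty=A(\nabla u_\infty)$. By \eqref{energy}, $\nabla u_k\to0$ locally in measure on $Z$. Consequently:
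\begin{enumerate}
\item[(L1)] $D\xi_\infty=s(x)I$ almost everywhere in $Z$, with $0\leq s\leq\lambda$;
\item[(L2)] the arclength measures of $\partial\Omega_k$ converge to the measure $\dv(\sigma n)$ of $u_\infty$.
\end{enumerate}

\begin{lemma}\label{line}
If $\xi_\infty$ is constant on a horizontal line, then for some $-\infty\leq b_1\leq b_2\leq\infty$,
$$u_\infty=(x_2-b_2)^++(b_1-x_2)^+,\qquad \xi_\infty={\rm const}+\big((x_2-b_2)^+-(b_1-x_2)^+\big)e_2 .$$
If $u_\infty\equiv0$, each disk lies in a single hole of $u_k$ for large $k$.
\end{lemma}
Proof: By convexity $\partial_{11}w_\infty=0$ everywhere. Off $Z$ this forces $\nabla u_\infty=\pm e_2$, which gives the form of $u_\infty$. The non-negative functions $\partial_{11}w_k$ tend to $0$ in $L^1_{loc}$, while on $Z\cap\Omega_k$ they are close to $\lambda$ in measure. So the area of $Z\cap\Omega_k$ tends to $0$ locally, which gives the form of $\xi_\infty$. If $u_\infty\equiv0$, the length of $\partial\Omega_k$ also tends to $0$ locally. Then some circle around the given disk misses $\overline{\Omega_k}$, and so lies in one convex hole.\cqfd

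\section{Examples}\label{examples}

\subsection{The hodograph equation}
Where $\nabla u$ is invertible, regard $x$ and $u$ as functions $X$ and $U$ of $q=\nabla u$. The Legendre transform $\varphi=q\cdot X-U$ satisfies $X=\nabla\varphi$, $U=r\varphi_r-\varphi$ and
\begin{equation}\label{legendre}
\varphi_{rr}+\mu\left(r^{-1}\varphi_r+r^{-2}\varphi_{\theta\theta}\right)=0.
\end{equation}
This implies
\begin{equation}\label{hodo}
\left(\frac\sigma\mu U_r\right)_r+\frac\sigma{r^2}U_{\theta\theta}=0.
\end{equation}
Conversely, if $U$ solves \eqref{hodo}, differentiation shows that the following forms are closed:
\begin{equation}\label{forms}
dV=\frac\sigma{r^2}U_\theta\,dr-\frac\sigma\mu U_r\,d\theta,\qquad
dX=\frac nr\,dU+\frac\tau\sigma\,dV,\qquad d\Xi=A(q)\,dX.
\end{equation}
The matrix $DX$ is symmetric and $(DX)_{nn}+\mu(DX)_{\tau\tau}=0$, so $\overline X$ is quasiregular. Where $X$ is injective, $U\circ X^{-1}$ is a solution with gradient $q$, and its map $\xi$ is $\Xi\circ X^{-1}$.

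If $\varphi_j(r)e^{ij\theta}$ solves \eqref{legendre}, then $\kappa=r\varphi_j'/\varphi_j$ solves
$$r\kappa'=\mu(j^2-\kappa)-\kappa(\kappa-1).$$
For $j\geq2$ and a small fixed $c$, the interval $[1+cj,j^2]$ is invariant as $r$ increases. So some solution stays in it on all of $(0,1]$, and we fix a corresponding $\varphi_j>0$. Then $f_j=r\varphi_j'-\varphi_j$ is positive, $f_j'=\mu(j^2-\kappa)\varphi_j/r\geq0$, and
\begin{equation}\label{decay}
f_j(r)\leq Cj\,(r/r')^{1+cj}f_j(r')\quad\mbox{ for }r\leq r'.
\end{equation}
Normalize $f_j(1)=1$, and put $f_0=1$, $f_{-j}=f_j$. A second solution of the $j$-th mode of \eqref{hodo} is
$$g_j(r)=f_j(r)\int_r^1\frac\mu{\sigma f_j^2},\qquad\mbox{ and }\quad f_jg_j\leq g_0.$$
Summing over all even integers $j$, define
\begin{align*}
U_\alpha&=\sum f_j(\min(r,\alpha))\,g_j(\max(r,\alpha))\,e^{ij(\theta-\pi/2)}\qquad(0<\alpha<1),\\
U_0&=g_0(r),\qquad\qquad U_1=\sum f_j(r)\,e^{ij(\theta-\pi/2)}.
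\end{align*}
By \eqref{decay} the series converge geometrically for $r\neq\alpha$, and $U_\alpha\to U_0$ smoothly in $0<r\leq1$ as $\alpha\to0$.

For $0<\alpha<1$, the flux $\sigma U_r/\mu$ of each mode jumps by $-1$ at $r=\alpha$. So $U_\alpha$ is a Green function of \eqref{hodo}, vanishing on $\partial\D$, with logarithmic poles at $\pm\alpha e_2$. Its value at $0$ is its mean on small circles, so the maximum principle applies and $U_\alpha>0$. On $\partial\D$ we have $d\Xi=0$ and $dX=\rho_\alpha\tau\,d\theta$, where
\begin{equation}\label{rho}
\rho_\alpha(\theta)=-\frac{\partial_rU_\alpha(1,\theta)}{\mu(1)}=\sum f_j(\alpha)\,e^{ij(\theta-\pi/2)}
\end{equation}
is positive by Hopf's lemma. It follows that $U_1>0$. This last function is the sum of two Poisson kernels with poles at $\pm e_2$.

\subsection{The domains $\Omega_\alpha$}
For $\alpha=0$ we get $X=n/\sigma(r)$, and $\Omega_0$ is the outside of the unit disk.

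Let $0<\alpha\leq1$. By \eqref{decay}, $X$ and $\Xi$ are continuous at $0$, and we let them vanish there. Consider $X$ on the first quadrant of $\D$, indented at the pole. As $U_\alpha$ is even in $q_1$ and in $q_2$, the boundary is mapped successively to:
\begin{itemize}
\item a path in the horizontal axis, from $0$ to a point $(b,0)$;
\item a convex arc with outer normal $e^{i\theta}$, $0\leq\theta<\pi/2$, going up and to the left;
\item if $\alpha<1$, a path in a vertical line $x_1=-T/2$;
\item the image of the indentation;
\item a path in the vertical axis, back to $0$.
\end{itemize}
If $\alpha<1$, then $X_2\to+\infty$ at the pole while $X_1$ stays bounded, by \eqref{forms}. If $\alpha=1$, the Poisson kernel is asymptotic, with its derivatives, to that of the equation with frozen coefficients. The image of the indentation is then asymptotic to a large quarter ellipse in the second quadrant.

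In both cases, points with $x_1>\max(b,0)$ have winding number zero once the indentation is small. They are not attained, since $X$ is open and reverses orientation. But $\partial_rX_1=U_r<0$ at $q=e_1$, so $b<0$. By the argument principle, $X$ maps the open quadrant homeomorphically onto the region bounded by the two axes, the arc and (if $\alpha<1$) the line $x_1=-T/2$.

The continuation of $X$ across the straight sides is given by reflection. The reflected regions do not overlap, so $X$ remains injective. We obtain an exceptional domain $\Omega_\alpha$ as described in Theorem \ref{main}, with period $Te_1$ if $\alpha<1$. Since its solution is smooth where $q\neq0$, $DX$ is invertible away from $0$ and the poles.

\subsection{A property of the periodic examples}
Let $0<\alpha<1$ and $a=\alpha e_2$. We identify $\Omega_\alpha/Te_1$ with $\D\setminus\{\pm a\}$. The functions $X_i,\Xi_i,U$ all solve $\LL\psi=0$ in $\Omega_\alpha$. Comparison with $c-\varepsilon X_2$, as $\varepsilon\to0$, shows:
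\begin{equation}\label{end}
\mbox{a solution which is positive near $a$ does not tend to $0$ at $a$.}
\end{equation}
The same holds at $-a$. Since $|DX|\leq C/|q-a|$, the three functions
$$\Xi_1-\lambda_-(\alpha)X_1,\qquad P=\lambda_+(\alpha)X_2-\Xi_2,\qquad Q=U-\frac\alpha{\lambda_+(\alpha)}\Xi_2$$
have bounded differentials near $a$. The first therefore vanishes on the whole vertical diameter, and all three are single valued. On the boundary of the upper half-disk, $\Xi_2=0$ and $P,Q\geq0$. The maximum principle (applied after adding $\varepsilon X_2$) and \eqref{end} give $P(a)>0$ and $Q(a)>0$. Define $\Gamma={\rm diag}(\gamma_1,\gamma_2)$ by
$$\gamma_1=\frac1{\lambda_-(\alpha)},\qquad
\gamma_2=\frac1{\lambda_+(\alpha)}-\frac{\alpha P(a)}{\lambda_+(\alpha)^2Q(a)},$$
and let
$$B=X-\Gamma\Xi,\qquad\beta=\frac BU,\qquad M(q)=I-\Gamma A(q)-\beta(q)\otimes q.$$
Then $U\,d\beta=M\,dX$. The value of $\gamma_2$ was chosen so that
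\begin{equation}\label{pole}
B=\frac{P(a)}{\lambda_+(\alpha)Q(a)}\,Ue_2+o(1)\quad\mbox{ as }q\to a.
\end{equation}
The map $\beta$ is odd and continuous in $\D$, and $|\beta(q)|\leq C/(1-|q|)$. The curve $B(\partial\D)$ bounds a centrally symmetric convex body $K_a$ with radius of curvature $\rho_\alpha$. We call $h_a$ its support function.

By rotation, these objects are defined for all $a\in\D\setminus\{0\}$. We add the index $a$ when needed, and put $K_0=\overline\D$ and $\Gamma_0=I/\lambda$.

\begin{lemma}\label{cont}
$h_a$ and $\Gamma_a$ depend continuously on $a\in\D$.
\end{lemma}
Proof: Green functions depend continuously on their poles, and the bounds on $dP$ and $dQ$ are locally uniform. So we only have to check that $\gamma_2\to1/\lambda$ as $\alpha\to0$. By the maximum principle, $P(a)\leq\max_{\partial\D}X_2\leq C$. Since $U_\alpha\to U_0$, we have $U\geq c$ and $|\Xi_2|\leq C$ on the boundary of the upper half of $D(0,1/2)$. Hence $Q(a)\geq c-C\alpha$.\cqfd

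\begin{proposition}\label{det}
$\det M(q)<0$ for all $q\in\D\setminus\{\pm a\}$.
\end{proposition}
Proof: Fix a unit vector $e$ and a real number $t$. We first show that $\{e\cdot\beta>t\}$ is connected. On $\partial\D$, $e\cdot B$ is positive on exactly one arc, and $e\cdot\beta\to+\infty$ there. So one component is adjacent to that arc.

Suppose $O$ is another component. Let $t'$ be the largest among $t$ and the values of $e\cdot\beta$ at the poles lying in $O$. Let $\psi=e\cdot B-t'U$, a solution of $\LL\psi=0$ which vanishes on no open set. Its upper limit is non-positive on $\partial O$ and, by \eqref{pole}, at the poles in $\overline O$. So $\psi<0$ in $O$ away from the poles. If $t'=t$, this contradicts the definition of $O$. Otherwise $\psi$ tends to $0$ at a pole in $O$, which contradicts \eqref{end}.

Replacing $(e,t)$ by $(-e,-t)$, we see that $\{e\cdot\beta<t\}$ is connected too. Now suppose $\det M(q)=0$ with $q\neq0,\pm a$. Then for some $e$ and $t$, the solution $e\cdot B-tU$ vanishes at $q$ together with its gradient. It has at least four sectors of alternating signs there. By the Jordan curve theorem, the two sets above cannot both be connected.

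Finally, $\det M(0)=(1-\lambda\gamma_1)(1-\lambda\gamma_2)<0$, since $\gamma_2<1/\lambda<\gamma_1$.\cqfd

\section{The comparison maps}\label{comparison}

We return to an arbitrary exceptional domain. For $a\in\D\setminus\{0\}$ define
$$Y=x-\Gamma_a\xi\ \mbox{ in }\C,\qquad E=u\,\beta_a(\nabla u),\quad\Psi=Y-E\ \mbox{ in }\Omega.$$
Thus $E=R\,B(\nabla u)$ with $R=u/U(\nabla u)$, and $|E|\leq Cu/\delta$.

\begin{lemma}\label{jac}
Let $u>0$ solve the equation in a connected open set, with $|\nabla u|<1$. Then $\det D\Psi\leq0$ where $\nabla u\neq0,\pm a$. Except for at most one pair $\pm a$, the fibers of $\Psi$ are countable.
\end{lemma}
Proof: Let $\eta=dx-R\,dX$, where $dX$ is pulled back by $q=\nabla u$. Then $dR=q\cdot\eta/U$ and $d\Psi=(I-\Gamma A)\eta-B\,dR=M\eta$. In other words,
$$D\Psi=M\cdot DX\cdot\big((DX)^{-1}-R\,D^2u\big).$$
The last factor $S$ is symmetric and satisfies $\mu S_{nn}+S_{\tau\tau}=0$. So each factor has non-positive determinant and locally bounded distortion.

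If $\nabla u$ is a constant other than $\pm a$, then $\Psi$ is affine and injective. If $\nabla u$ is not constant, then $\overline\Psi$ is locally quasiregular off a discrete set. It has countable fibers unless it is constant. In that case $\eta=0$, so $u$ is a constant multiple of $U_a(\nabla u)$. This determines $\pm a$, since Green functions with different poles are not proportional on any open set.\cqfd

\subsection{Contact points}
Parametrize the boundary of a hole $K$ as $x(\theta)$, by its outer normal $n=e^{i\theta}$. Let $\rho_K$ and $\rho$ be the radii of curvature of $K$ and $K_a$, and write $h=h_a$. Since $u_{nn}=-1/(\mu(1)\rho_K)$ on $\partial K$, \eqref{rho} shows that $R$ extends continuously to $\partial K$ with value $\rho_K/\rho$. So $E$ and $\Psi$ are continuous on $\overline\Omega$.

Call $y\in\C$ {\em generic} if it is a regular value of $\Psi$ and lies outside $Y(\partial\Omega)$, $\Psi(\partial\Omega)$ and $\Psi(\{\nabla u=0,\pm a\})$. Almost every $y$ is generic. Fix such a $y$. A {\em contact point} is a point of $\partial\Omega$ at which $Y-y=sE$ for some $s\in[0,1]$. Necessarily $0<s<1$.

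On $K$ we have $Y-y=x-z_K$, where $z_K=y+\Gamma_a\xi(K)$. Let
$$H(\theta)=\frac{(x(\theta)-z_K)\cdot n}{h(\theta)}.$$
Then
\begin{equation}\label{frame}
x-z_K=HB+hH'\tau,\qquad(R-H)\rho=hH''+2h'H'.
\end{equation}
Hence the contact points on $\partial K$ are exactly the local minima of $H$ at which $H>0$, and they are non-degenerate. For an open set $W$, let
$$m_K(W)=\#\{\mbox{contact points in }\partial K\cap W\}-\mathbf 1_{K\cap W}(z_K).$$
For a bounded hole we write $m_K=m_K(\C)$. Note that $m_K\geq0$, since $H>0$ when $z_K\in K$.

Let $\vartheta$ be continuous, equal to $0$ on $[0,\frac12]$, affine on $[\frac12,1]$ and equal to $1$ on $[1,\infty)$. The maps
$$\Psi^\varepsilon=Y-\vartheta(u/\varepsilon)E$$
are continuous in the whole plane.

\begin{lemma}\label{degree}
Let $W$ be bounded and open. Assume that $\partial W$ contains no contact point, and that $\Psi^\varepsilon\neq y$ on $\partial W$ for $0<\varepsilon\leq\varepsilon_0$. Then
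$$\sum_Km_K(W)\leq-\deg(\Psi^{\varepsilon_0},W,y).$$
\end{lemma}
Proof: The degree does not depend on $\varepsilon$, so we count the solutions of $\Psi^\varepsilon=y$ for small $\varepsilon$. Those in the holes are the points $z_K\in K$, with index $1$. Those with $u>\varepsilon$ have index $-1$ by Lemma \ref{jac}. The others are close to contact points.

Near a contact point, use the positively oriented coordinates $(t,\theta)$, where $t=u/\varepsilon\in[0,1]$ and $x(\theta)$ is the nearest boundary point. By \eqref{frame}, $\Psi^\varepsilon-y$ converges uniformly to $(H-\vartheta(t)R)B+hH'\tau$. The frame $(B,\tau)$ is positive. The first coefficient goes from positive to negative as $t$ increases, and the second from negative to positive as $\theta$ increases. So each contact point contributes $-1$.\cqfd

\subsection{Holes with many contact points}
A {\em model hole} is a translate of a dilate of some $K_a$, $a\in\D$. Let $K$ be a compact convex set with non-empty interior and support function $h_K$. Its Steiner point $s_K$ is the interior point such that $h_K-s_K\cdot n$ is orthogonal to $\cos\theta$ and $\sin\theta$.

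We say that a function on the circle has {\em $N$ wells} if it is alternately strictly above and strictly below some constant at $2N$ cyclically ordered points. This property is stable under uniform perturbation, and it gives $N$ local minima.

\begin{lemma}\label{wells}
Assume that $K$ is not a model hole, and let $H_a=(h_K-s_K\cdot n)/h_a$.
\begin{enumerate}
\item $H_a$ has two wells for every $a\in\D$.
\item $H_a$ has three wells for some $a\in\D$.
\end{enumerate}
\end{lemma}
Proof: By the Sturm--Hurwitz theorem, a non-zero continuous function orthogonal to the trigonometric polynomials of degree less than $N$ changes sign at least $2N$ times. Let $t$ be the mean of $h_K$. The function $h_K-s_K\cdot n-th_a$ is non-zero and has no modes of order $0$ or $1$. This proves (1).

The positive measure $h_K+h_K''$ is not supported on two antipodal points, so its second Fourier coefficient has modulus less than $t$. The function $f_2$ goes continuously from $0$ to $1$. By \eqref{rho}, we can choose $|a|$ and $\arg a$ so that the modes of order $2$ cancel too. This proves (2).\cqfd

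\begin{lemma}\label{onto}
If two vectors satisfy $s\cdot v>|v|^2>0$, then $\Gamma_av=s$ for some $a\in\D$.
\end{lemma}
Proof: As $a$ runs over the circle $|a|=\alpha$, the complex quotient $\Gamma_av/v$ describes the circle $\mathcal C_\alpha$ with diameter $[\gamma_2,\gamma_1]$. Let $\zeta=s/v$, so $\Re\zeta>1$. The quantity $(\Re\zeta-\gamma_1)(\Re\zeta-\gamma_2)+(\Im\zeta)^2$ is non-negative at $\alpha=0$. It is negative for $\alpha$ near $1$, since $\gamma_1\to\infty$ and $\gamma_2<1/\lambda_+(\alpha)\to1$. By Lemma \ref{cont} it vanishes for some $\alpha$.\cqfd

\section{The degree at infinity}\label{infinity}

This section is devoted to the following bound.

\begin{theorem}\label{bound}
For almost every $a\in\D$ and every generic $y$, each bounded hole satisfies $m_K\leq1$.
\end{theorem}

Normalize $0\in\partial\Omega$, $\xi(0)=0$ and $w(0)=0$. Since $0\leq D\xi\leq I$, we have
\begin{equation}\label{coco}
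w\geq0,\qquad x\cdot\xi(x)\geq|\xi(x)|^2.
\end{equation}
A {\em blow-down} is a limit with $x_k=0$, $\xi_k(0)=0$ and $r_k\to\infty$. Blow-downs form a compact set which is invariant under dilations. Objects attached to $u_k$ or $u_\infty$ carry the same index. Rescaling turns $y$ into $y/r_k$, which tends to $0$. We distinguish two cases.

\subsection{The case $\liminf_{x\to\infty}|\xi(x)|/|x|=0$}\label{flatcase}

\begin{proposition}\label{flat}
In this case, after a rotation, some blow-down is $(|x_2|,x_2e_2)$ or $(x_2^+,x_2^+e_2)$.
\end{proposition}
Proof: For a blow-down, consider the convex set $\Sigma=\{\xi_\infty=0\}=\{w_\infty=0\}$. By \eqref{lip}, $u_\infty=0$ on $\Sigma$. If $\Sigma$ contains a line, Lemma \ref{line} applies, and $u_\infty\not\equiv0$ because $0\in\partial\Omega_k$. Blowing down once more gives the result. So assume by contradiction that no $\Sigma$ contains a line.

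By hypothesis, some $\Sigma$ contains a segment issuing from $0$. The tangent cone of any $\Sigma$ at $0$ is contained in the set $\Sigma$ of another blow-down. Choose a blow-down for which $\Sigma$ contains a sector with vertex $0$ and maximal angle $\omega\in[0,\pi)$. Then $\Sigma$ equals this sector, say $\Sigma=\{-\omega\leq\arg x\leq0\}$.

Recenter this blow-down at $je_1$ and let $j\to\infty$. By a diagonal argument we get a limit to which Lemma \ref{line} applies. As $\xi_\infty$ is not constant on $D(je_1,1)$, we can choose the diagonal sequence so that the unit disk is never inside a hole. The limit is therefore non-zero on an upper or a lower half-plane. If $\omega>0$ it is an upper one, and if $\omega=0$ we may assume so by reflection.

Hence for each $t>0$, $(u_\infty,\xi_\infty)$ takes values arbitrarily close to $(t,te_2)$. By \eqref{lip}, $u_\infty\geq t-|\xi_\infty-te_2|$ everywhere. Letting $t\to\infty$ gives $u_\infty\geq\partial_2w_\infty$, which is positive in the open first quadrant.

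In that quadrant, $0\leq w_\infty\leq x_2^2/2$ and $\partial_{11}w_\infty\geq\lambda_-\geq c\delta$. Convexity in $x_1$ gives
$$\int_1^2\delta(x_1,x_2)\,dx_1\leq Cx_2^2.$$
So $\delta=0$ on $(1,2)\times\{0\}$, $u_\infty$ is smooth up to this segment, and $\partial_{22}u_\infty=-\partial_2\delta=0$ there. Hopf's lemma applied to $\partial_2u_\infty\leq1$ gives $\nabla u_\infty\equiv e_2$ in the quadrant, hence in the upper half-plane. Then $\Sigma$ contains the horizontal axis, a contradiction.\cqfd

Proof of Theorem \ref{bound} in this case: We use the blow-down of Proposition \ref{flat}. For almost every $a$ we have $e_2\cdot\Gamma e_2\neq1$, and then $|Y_\infty(x)|\geq c|x|$. To shorten the notation, we subtract $y/r_k$ from $Y_k$ and from $\Psi_k^\varepsilon$.

Let $\|\cdot\|$ be the norm with unit ball $K_a$. Let $\nu(v)$ be the outer normal of $K_a$ at $v/\|v\|$, and put
$$\chi(v)=\big|\nabla\|v\|\big|\,(1-\nu\cdot\Gamma\nu),$$
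modified in $\|v\|<1/2$ so as to be smooth. For small $t$ and $\ell\in[1,2]$, define
$$G_k=\|Y_k\|-\min(u_k,t)\,\chi(Y_k),\qquad W_k=\{\|Y_\infty\|<3\}\cap\{G_k<\ell\}.$$
For large $k$, $W_k$ contains $\{\|Y_\infty\|\leq3/4\}$, and $\partial W_k$ lies in the annulus $\mathcal A=\{3/4<\|Y_\infty\|<3\}$.

Let $F_k$ be the set of $x\in\mathcal A$ where $0<u_k\leq t/2$ and $Y_k=sE_k$ for some $s\in[0,1]$. At such a point $|E_k|\geq c$, so $\delta\leq Cu_k$. Since $Y_k$ is a positive multiple of $B(\nabla u_k)$, we also have $\nu(Y_k)=n+O(u_k)$, where $n=n(x)$. By \eqref{harnack}, in $D(x,u_k(x)/2)$,
$$\nabla u_k=n+O(u_k),\qquad DY_k=I-\Gamma n\otimes n+O(u_k).$$
There $\nabla\|Y_k\|=\chi(Y_k)n+O(u_k)$, so $\nabla G_k=O(u_k)$. By Lemma \ref{cover}, if $t$ is small we can choose $\ell=\ell_k$ outside $G_k(F_k)$, and different from the values of $G_k$ at contact points.

On $\mathcal A\cap\{u_k\geq t/4\}$ we have $\nabla u_k\to\pm e_2$. So $|E_k|\to\infty$ there, and the direction of $E_k$ tends to that of $\pm B(e_2)$. Thus Lemma \ref{degree} applies to $W_k$ with $\varepsilon_0=t/2$.

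The vector $B(e_2)$ has positive second coordinate, while $Y_k$ is nearly horizontal where $t/4\leq u_k\leq t/2$. So $\Psi_k^{t/2}$ has no zero in $\mathcal A$, and we can compute its degree on the curve $\|Y_\infty\|=1$. Along the upper half, its direction goes from $e_1$ through $-B(e_2)$ to $-e_1$, turning by $-\pi$. Along the lower half it turns by $-\pi$ if $u_\infty=|x_2|$, and by $\pi$ if $u_\infty=x_2^+$. Therefore $\sum m_K(W_k)\leq1$.

Each term is non-negative. Indeed, if $z_K\in K\cap W_k$, then $Y_k(z_K)=0$, so $z_K=o(1)$. The point of $\partial K$ nearest to $z_K$ for $\|\cdot\|$ minimizes $H$, so it is a contact point. It is also $o(1)$, because $0$ is not interior to $K$, so it lies in $W_k$. Finally, a given bounded hole of $\Omega$, once rescaled, lies in $W_k$ for large $k$.\cqfd

\subsection{The remaining case}
Now $|\xi(x)|\geq c|x|$ for large $|x|$, so all holes are bounded. Every blow-down satisfies $c|x|\leq|\xi_\infty|\leq|x|$. It also satisfies $|\nabla u_\infty|<1$ off $Z$, since otherwise $\xi_\infty$ would be constant on a line.

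\begin{proposition}\label{finite}
For almost every $a$ and every generic $y$, $\sum_Km_K$ is finite. If some blow-down has the form $(|b\cdot x|,A(b)x)$ with $b\in\D$, the sum is at most $1$.
\end{proposition}
Proof: Fix a blow-down. By Lemma \ref{jac}, for all but countably many $a$, the zeros of $\Psi_\infty$ off $Z$ form a countable set.

\smallskip
{\em Step 1: for almost every $(a,\ell)$, $Y_\infty$ has no zero in $Z\cap\{|\xi_\infty|=\ell\}$.} Fix $\alpha=|a|$ and let $Z_\alpha=\{x\in Z\setminus\{0\}:x/\xi_\infty(x)\in\mathcal C_\alpha\}$. On $Z_\alpha$, the equation $x=\Gamma_a\xi_\infty$ determines $\pm a$ as a locally Lipschitz function of $x$. The bad pairs form the image of $Z_\alpha$ by $(\arg a,|\xi_\infty|)$. By the area formula, it suffices to show that $D\xi_\infty=0$ almost everywhere in $Z_\alpha$.

By (L1), the Jacobian of $x/\xi_\infty$ on $Z$ is $|\xi_\infty-sx|^2/|\xi_\infty|^4$. It vanishes almost everywhere in $Z_\alpha$, since $\mathcal C_\alpha$ has zero area. Where $s\neq0$ this gives $x/\xi_\infty=1/s\geq1/\lambda>\gamma_2$, hence $x/\xi_\infty=\gamma_1(\alpha)$. As $\gamma_1$ is strictly increasing, this happens on a set of positive area for only countably many $\alpha$.

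\smallskip
{\em Step 2: choice of the domains.} Fix $a$ and $\ell_0>0$ as above. There is $0<\eta<\ell_0/4$ such that $|Y_\infty|\geq2\eta$ wherever $u_\infty\leq\eta$ and $\big||\xi_\infty|-\ell_0\big|\leq2\eta$. Choose $L$ so that $\delta\geq Lu$ implies $|E|\leq\eta/2$. For small $t<\eta$ let
$$G_k=\big|\xi_k-\min(u_k,t)\nabla u_k\big|.$$
These functions are continuous, differ from $|\xi_k|$ by at most $t$, and converge locally uniformly to $G_\infty$. The sets $\{G_k\leq2\ell_0\}$ lie in a fixed disk. Let $F_k$ be the part of this disk where $0<u_k\leq t/2$ and $\delta\leq Lu_k$.

For $x\in F_k$, \eqref{harnack} shows that $\xi_k-u_kn(x)$ has differential $O(\delta(x))$ in $D(x,u_k(x)/2)$. So $G_k$ oscillates there by $O(u_k(x)^2)$. By Lemma \ref{cover}, $G_k(F_k)$ has measure less than $\eta$ if $t$ is small. After passing to a subsequence, there is therefore $\ell\in(\ell_0-\eta,\ell_0+\eta)$ outside all the sets $G_k(F_k)$. We may also avoid the countably many values of the $G_k$ on holes, and of $G_\infty$ at zeros of $\Psi_\infty$ off $Z$. Let $W_k=\{G_k<\ell\}$. It contains $D(0,\ell_0/2)$, and its boundary meets no hole.

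\smallskip
{\em Step 3: the degree.} Let $\varepsilon\leq t/2$ and let $k$ be large. On $\partial W_k\cap\{u_k\leq t/2\}$ we have $|Y_k|\geq\eta$ and $|E_k|\leq\eta/2$. On the rest of $\partial W_k$, $\Psi_k^\varepsilon=\Psi_k$ is bounded away from zero by the choice of $\ell$. So $|\Psi_k^\varepsilon|\geq c_0>0$ on $\partial W_k$. As $\Psi_k^{t/2}\to\Psi_\infty^{t/2}$ locally uniformly, Lemma \ref{degree} gives
$$\sum_{K\subset W_k}m_K\leq-\deg(\Psi_\infty^{t/2},W_k,0).$$
Only finitely many components of $\{|\Psi_\infty^{t/2}|<c_0/2\}$ contain a zero in our fixed disk, and each is either inside or outside $W_k$. So the right-hand side is bounded independently of $k$. Every hole, once rescaled, eventually lies in $W_k$. This proves the first assertion.

In the second situation, $\Psi_\infty^{t/2}=M(b)x+O(t)$ because $\beta$ is odd. For $a\neq\pm b$ and small $t$, the degree is $-1$ by Proposition \ref{det}.\cqfd

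We now use the first assertion to produce the blow-down required by the second.

\begin{lemma}\label{isolated}
Along a blow-down, let holes $K^k$ of $u_k$ converge to a compact set $K$ with non-empty interior. Then $|\xi_k(K')-\xi_k(K^k)|\geq c>0$ for all other holes $K'$ of $u_k$.
\end{lemma}
Proof: Otherwise, along a subsequence, there are holes with $\xi_k(K')-\xi_k(K^k)=d_k\nu_k$, where $0<d_k\to0$, $|\nu_k|=1$ and $\nu_k\to\nu$. The integral of $(n\cdot\nu)^+$ on $\partial K^k$ is a width of $K^k$. So for some $c>0$, the arc where $n\cdot\nu\geq c$ has length at least $c$. It contains a subarc of length $\sqrt{d_k}$ whose total curvature tends to $0$.

Rescale by $1/d_k$ at the midpoint of this subarc, with $\xi$ normalized to vanish on $K^k$. The hole converges to a half-plane $\{x\cdot n\leq0\}$ with $n\cdot\nu\geq c$. By Lemma \ref{line} and (L2), the limit is $u=(x\cdot n)^+$, $\xi=(x\cdot n)^+n$. Apply \eqref{lip} to the point $tn$ and a point of $K'$. In the limit we get $t\leq|tn-\nu|$, which is false for large $t$.\cqfd

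\begin{proposition}\label{wedge}
Some blow-down has the form $(|b\cdot x|,A(b)x)$ with $b\in\D$.
\end{proposition}
Proof: We first find a blow-down along which the area of the holes tends to $0$ locally. Suppose that a given one does not have this property. The holes meeting a fixed disk are uniformly bounded, and have bounded total perimeter by \eqref{energy}. The area of a convex set is at most its perimeter times its inradius. So a subsequence of holes $K^k$ converges to a set $K$ as in Lemma \ref{isolated}.

We claim that $K$ is a model hole. The hole containing $0$ shrinks to a point, so $\xi_\infty(K)\neq0$ by Lemma \ref{isolated}. Inequality \eqref{coco} holds on $K$, hence strictly at the interior point $s_K$. By Lemma \ref{onto}, $\Gamma_{a_0}\xi_\infty(K)=s_K$ for some $a_0$. If $K$ is not a model hole, then $H_{a_0}$ has two wells by Lemma \ref{wells}. For $a$ near $a_0$, generic $y$ and large $k$, the function $H$ of $K^k$ is then positive and has two wells, so $m_{K^k}\geq1$. The $K^k$ come from infinitely many holes of $\Omega$. This contradicts Proposition \ref{finite} and proves the claim.

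As $\xi_k$ is $1$-Lipschitz, Lemma \ref{isolated} also shows that the other holes stay away from $K$. By Harnack's inequality and (L2), $u_\infty$ is a positive solution in a collar around $K$, with $|\nabla u_\infty|=1$ on $\partial K$. By Proposition \ref{unique}, $u_\infty$ is positive in a domain similar to some $\Omega_\alpha$ with $\alpha<1$. So $Z$ lies in a strip. Multiplying $r_k$ by factors which tend slowly to infinity, we obtain the desired blow-down.

Consider this blow-down. In complex notation, $A(q)v=m(r)v+d(r)e^{2i\theta}\overline v$, with $d(0)=0$, $m'=\sigma(1-\mu)/2$ and $d'=\sigma(1+\mu)/2$. So $|m'|\leq\frac{\Lambda-1}{\Lambda+1}d'$, which implies
$$|A(q)-A(q')|^2\leq-C\det\big(A(q)-A(q')\big).$$
For a fixed vector $v$, the differential of $\xi_k(\cdot+v)-\xi_k$ satisfies this inequality off a set whose area tends to $0$ locally. By weak continuity of Jacobians, the conjugate of $\xi_\infty(\cdot+v)-\xi_\infty$ is quasiregular. It is bounded, hence constant by Liouville's theorem. So $\xi_\infty$ is linear.

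If $u_\infty\equiv0$, then $D\xi_k\to A(0)$ in measure, and we take $b=0$. Otherwise $A(\nabla u_\infty)$ is constant off $Z$, so $\nabla u_\infty=\pm b\neq0$ there. Then $Z$ has zero area by (L1), and $u_\infty=|b\cdot x|$.\cqfd

Propositions \ref{finite} and \ref{wedge} complete the proof of Theorem \ref{bound}.

\section{Classification results}\label{classification}

Theorem \ref{main} follows from Section \ref{examples} and the next two statements.

\begin{theorem}
An exceptional domain with a bounded hole is similar to $\Omega_\alpha$ for some $0\leq\alpha<1$.
\end{theorem}
Proof: Let $K$ be a bounded hole, and suppose it is not a model hole. By Lemmas \ref{cont} and \ref{wells}, the function $(h_K-z\cdot n)/h_a$ is positive and has three wells for an open set of pairs $(a,z)$. For such a pair, $m_K\geq2$ whenever $y=z-\Gamma_a\xi(K)$ is generic. This contradicts Theorem \ref{bound}.

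So $K$ is a hole of a domain $\Omega'$ similar to some $\Omega_\alpha$ with $\alpha<1$. By Proposition \ref{unique}, $u$ is positive in $\Omega'$ and vanishes on $\partial\Omega'$. As $\Omega$ is connected, $\Omega=\Omega'$.\cqfd

\begin{theorem}
An exceptional domain with no bounded hole is a half-plane or is similar to $\Omega_1$.
\end{theorem}
Proof: Assume that $\Omega$ is not a half-plane. Each hole contains a ray, on which $\xi$ is constant, so Proposition \ref{flat} applies. By (L2), the length of $\partial\Omega\cap D(0,r_k)$ is at most $(4+o(1))r_k$. Each hole contributes at least $(2-o(1))r_k$, so there are at most two holes.

By the theorems of Stoilow, Riemann and Carath\'eodory, we can identify $\overline\Omega$ with $\overline\D$ minus one or two boundary points, in such a way that $\overline{\nabla u}$ becomes holomorphic. It is bounded and has modulus $1$ on the circle. Along the circle it has one-sided limits at the missing points, because the holes are convex. By Lindel\"of's theorem it is continuous on $\overline\D$, so it is a non-constant finite Blaschke product.

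The normal turns by at most $\pi$ along each hole. So there are two holes, the normal turns by exactly $\pi$ along each, and the product has degree one. After a rotation, $\nabla u$ is a homeomorphism from $\overline\Omega$ to $\overline\D\setminus\{\pm e_2\}$. It is a local diffeomorphism where $\nabla u\neq0$, since at a zero of $D^2u$ it would be branched.

The Legendre transform $\varphi$ is therefore $C^1$ in $\D$ and solves \eqref{legendre} away from $0$. Its Fourier coefficients of order $j\neq0$ are $O(r)$ with bounded derivative at $0$. The Wronskian of two solutions of the same mode is a multiple of $1/\sigma$, which is unbounded. So these coefficients are multiples of $\varphi_{|j|}$ for $|j|\geq2$, and of $r$ for $|j|=1$. The derivative of the coefficient of order $0$ is a multiple of $1/\sigma$, hence zero. Thus
$$U=r\varphi_r-\varphi=\sum_{|j|\neq1}b_jf_j(r)e^{ij\theta}.$$
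As $r\to1$, the positive measures $U(r,\theta)d\theta$ converge to the measure with Fourier coefficients $b_j$, where $b_{\pm1}=0$. It is supported at $\theta=\pm\pi/2$, so its two atoms are equal. Hence $U$ is a multiple of $U_1$, and $\Omega$ is similar to $\Omega_1$ by \eqref{forms}.\cqfd

\end{document}
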